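\documentclass[11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb}
\usepackage[margin=1in]{geometry}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\tr}{\operatorname{tr}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\inv}{\mathrm{inv}}
\newcommand{\ee}{\mathbb E}
\newcommand{\pp}{\mathbb P}
\newcommand{\cc}{\mathbb C}
\newcommand{\rr}{\mathbb R}
\newcommand{\nn}{\mathbb N}
\newcommand{\dd}{\mathbb D}
\newcommand{\cH}{\mathcal H}
\newcommand{\cM}{\mathcal M}
\newcommand{\cA}{\mathcal A}
\newcommand{\cC}{\mathcal C}
\newcommand{\cE}{\mathcal E}
\newcommand{\cS}{\mathcal S}
\newcommand{\cL}{\mathcal L}
\newcommand{\one}{\mathbf 1}

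\begin{document}

\title{Regeneration and dimension of quantum trajectories}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Quantum trajectories describe a system conditioned on the outcomes of repeated measurements. They need not be $\varphi$-irreducible, and their outcomes have infinite memory. We show that they nevertheless regenerate. For every irreducible instrument in finite dimension, the record is, after a delay, a concatenation of independent and identically distributed words with exponential tails. This requires no randomization, purification or perfect detection. We use it to study the invariant measure of stable instruments with finitely many outcomes. That measure is a countable mixture of images of the stationary measure of an i.i.d.\ matrix product, and it is exact dimensional for invertible or algebraic instruments. For a qubit we find its dimension for every purifying perfect instrument. Unless the measure is atomic, the dimension is an entropy rate divided by the purification rate, capped at $1$ or $2$. No separation or arithmetic condition is imposed.
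\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
{\small\tableofcontents}

\section{Introduction}

The state of a quantum system under repeated measurements is a Markov chain, called a quantum trajectory. Maassen and K\"ummerer \cite{MK} showed that it tends to purify. Benoist, Fraas, Pautrat and Pellegrini \cite{BFPP} proved that irreducibility and purification make its invariant measure $\nu_\inv$ unique. Limit theorems and a spectral gap followed \cite{BFP,BHP}, and uniqueness was extended to imperfect measurements in \cite{ABBP}.

Much less is known about $\nu_\inv$ itself. The chain is in general not $\varphi$-irreducible \cite[Section~8]{BFP}, so the usual splitting into independent excursions is unavailable. The theory of i.i.d.\ matrix products does not apply either, because Born's rule makes the law of each matrix depend on all the earlier ones. Benoist, Lill and Vogel \cite{BLV} got around this by drawing the probe basis at random at each step. If its law dominates the Haar measure and the channel is multiplicatively primitive, they obtain $\varphi$-irreducibility. With invertible Kraus operators, they also obtain that $\nu_\inv$ is equivalent to the uniform measure. In this article we ask what structure and regularity are present without such a randomization.

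Our first main result is that independence can always be recovered. By Theorem~\ref{thm:regen}, the record of any irreducible instrument can be cut into i.i.d.\ words. The state does not return to a fixed law at the cuts. What is renewed is the law of the future outcomes. With finitely many outcomes, the record is therefore a hidden Markov chain with a countable state space and exponential return times. Finitely many hidden states do not suffice, even for a qubit \cite{FLW}. Regenerative representations are classical for Gibbs measures and for chains whose conditional probabilities have summable variations \cite{Lal,Ber}. Here the conditional probabilities need be neither continuous nor bounded below. The closest earlier result we know for such processes is the weak Bernoulli property of matrix Gibbs states \cite{Pir}.

Our second main result transfers this structure to the invariant measure. Theorem~\ref{thm:exact} expresses $\nu_\inv$ through an i.i.d.\ product of invertible matrices, even if the instrument is singular or imperfect. Exact dimensionality, known for i.i.d.\ products \cite{Rap,LL}, then follows in every dimension $d$ for invertible or algebraic instruments.

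Our third main result computes the dimension for a qubit -- see Theorem~\ref{thm:qubit}. In the generic case it reads
\[
\dim\nu_\inv=\min\Big\{2,\ \frac{h}{L-h}\Big\},
\]
where $h$ is the entropy rate of the record and $L$ is explicit. The denominator is the purification rate. Formulas of this type go back to Hochman \cite{Hoc}. Under Diophantine conditions they were proved for finitely supported i.i.d.\ products in $\mathrm{SL}_2(\rr)$ \cite{HS} and $\mathrm{SL}_2(\cc)$ \cite{RR}, and for holomorphic iterated function systems \cite{FR}. For self-similar measures on the line, the condition was removed in \cite{OAI,KK2}. These works concern independent weights and finitely many maps. Our theorem concerns Born weights and has no Diophantine condition. In particular, it applies when the probe basis is drawn once at random and then kept fixed.

We do not decide absolute continuity when the dimension is $2$, and we do not compute the dimension for $d\geq3$.

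The setup is in Section~\ref{sec:setup} and the results are in Section~\ref{sec:main}. Section~\ref{sec:mobius} proves a dimension formula for the countable systems of M\"obius maps that regeneration produces. Section~\ref{sec:proofs} contains the proofs of the main results, and Section~\ref{sec:xpl} treats an example.

\section{Setup and assumptions}\label{sec:setup}

Logarithms are in base $2$ and $H$ is Shannon entropy. Let $d\geq2$ and let $\cH$ be the real space of Hermitian $d\times d$ matrices. A \emph{state} is a positive semi-definite element of $\cH$ of trace one.

An \emph{instrument} is a measurable family $(T_a)_{a\in\Omega}$ of completely positive maps, indexed by a standard $\sigma$-finite measure space $(\Omega,\mu)$, such that $\Phi^*=\int T_a\,d\mu(a)$ preserves the trace. It is \emph{perfect} if $T_a\rho=v_a\rho v_a^*$ for some matrices $v_a$. It is \emph{finite} if $\Omega$ is finite, $\mu$ is the counting measure and no $T_a$ is zero. The randomized measurements of \cite{BLV} are perfect instruments with $\Omega=U(k)$.

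For a word $w=a_1\dotsb a_n$, put $|w|=n$, $T_w=T_{a_n}\dotsb T_{a_1}$ and $v_w=v_{a_n}\dotsb v_{a_1}$. Write $T_w\cdot\rho=T_w\rho/\tr T_w\rho$. Given an initial state $\rho$, the \emph{record} $\omega\in\Omega^\nn$ has the law $\pp_\rho$ whose $n$-th marginal is $\tr(T_w\rho)\,d\mu^{\otimes n}(w)$. The \emph{quantum trajectory} is the Markov chain $\rho_n=T_{\omega_1\dotsb\omega_n}\cdot\rho$.

\begin{definition}[Irreducibility]
The instrument is irreducible if $(\mathrm{Id}+\Phi^*)^{d-1}\rho$ is positive definite for every state $\rho$. It is primitive if some power of $\Phi^*$ maps all states to positive definite ones.
\end{definition}

For perfect instruments, irreducibility means that the $v_a$ have no common proper invariant subspace \cite[Appendix~A]{BLV}. We always assume irreducibility. Then $\Phi^*$ has a unique invariant state $\rho_*$, which is positive definite \cite{EH}, and the Ces\`aro means of $\Phi^{*n}\rho$ converge to it. The law $\pp=\pp_{\rho_*}$ is stationary. We set
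\[
\pi(w)=\tr T_w\rho_*,\qquad y_w=T_w\cdot\rho_* .
\]
By positivity, $\|T_w\|$ and $\pi(w)$ agree up to constant factors. We write $\ee_n$ for the average over words of length $n$ under $\pp$.

\begin{definition}[Stability]
The instrument is stable if $\ee_\rho\|\rho_n-y_{\omega_1\dotsb\omega_n}\|\to0$ for every state $\rho$.
\end{definition}

Stability is studied in \cite{ABBP}. For perfect instruments it follows from purification. Indeed,
\[
\|T_w\rho-\tr(T_w\rho)y_w\|\leq C\|{\wedge^2}T_w\|/\pi(w)\leq C\|{\wedge^2}v_w\|,
\]
and $\int\|{\wedge^2}v_w\|\,d\mu^{\otimes n}\to0$ by \cite[Lemma~3.3]{BFPP}. For a finite perfect instrument on a qubit, purification means that some $v_a$ is not a multiple of a unitary, that is, $\sum_a|\det v_a|<1$.

A stable trajectory has a unique invariant probability measure $\nu_\inv$, with the following description. Extend $\pp$ to two-sided sequences. Then $y_{\omega_{-n+1}\dotsb\omega_0}$ is a bounded martingale, and $\nu_\inv$ is the law of its limit $y_\infty$. To see this, note that invariant measures exist because the chain is Feller. Each has barycenter $\rho_*$, so it produces the record $\pp$, and stability identifies it with the limit law of $y_{\omega_1\dotsb\omega_n}$.

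\begin{definition}[Exact dimension]
A measure $\nu$ is exact dimensional, of dimension $\dim\nu=\alpha$, if $\log\nu(B(x,r))/\log r\to\alpha$ as $r\to0$ for $\nu$-almost every $x$.
\end{definition}

In that case $\alpha$ is also the Hausdorff dimension and the entropy dimension of $\nu$ \cite{You82}.

\section{Main results}\label{sec:main}

\subsection{Regeneration}

\begin{theorem}\label{thm:regen}
Assume the instrument is irreducible. There exist a probability measure $p$ on nonempty words, probability measures $p_\rho$ on words, and constants $C,c>0$ with the following property. For every state $\rho$, if $B_0\sim p_\rho$ and $B_1,B_2,\dotsc\sim p$ are independent, then the concatenation
\[
B_0B_1B_2\dotsb
\]
has law $\pp_\rho$. Moreover, for all $i,n\geq0$, the probability that $|B_i|>n$ is at most $C2^{-cn}$.
\end{theorem}

We call the words $B_1,B_2,\dotsc$ \emph{blocks}. The theorem covers every randomization in the sense of \cite{BLV}, singular or not.

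\begin{corollary}\label{cor:hmm}
The stationary record of a finite irreducible instrument is a function of a stationary irreducible Markov chain with countably many states and exponential return times. If the instrument is primitive, the record is a finitary factor of an i.i.d.\ process.
\end{corollary}

Both statements are proved in Section~\ref{sec:proof regen}.

\subsection{Structure of the invariant measure}

\begin{theorem}\label{thm:exact}
Assume the instrument is finite, irreducible and stable. Then $p$ in Theorem~\ref{thm:regen} can be chosen so that all the maps $T_B$, $B\in\supp p$, have the same range $E\subset\cH$ and are invertible on it. For any such $p$,
\begin{equation}\label{eq:mixture}
\nu_\inv=\sum_u q(u)\,(T_u)_*\nu_p .
\end{equation}
Here $q$ is a probability on prefixes of blocks, each $T_u$ is injective on $E$ and acts projectively, and $\nu_p$ is the law of $\xi=\lim_n y_{B_n\dotsb B_1}$.

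Assume in addition one of the following:
\begin{enumerate}
\item[(a)] the $T_a$ have a common range on which they are invertible;
\item[(b)] the $T_a$ have algebraic matrix entries.
\end{enumerate}
Then $\xi$ spans the top Oseledets space of the i.i.d.\ product $T_{B_1}\dotsb T_{B_n}|_E$, and $\nu_\inv$ is exact dimensional with $\dim\nu_\inv=\dim\nu_p$.
\end{theorem}

Condition (a) holds for perfect instruments with invertible $v_a$. It also holds for classical filters with invertible matrices, for which $\nu_\inv$ is the Blackwell measure. The proof is in Section~\ref{sec:proof exact}.

\subsection{Dimension for a qubit}

Let $d=2$ and consider a finite perfect instrument. Invertible $v_a$ act on the Bloch sphere as M\"obius maps $[v_a]$. With $w=\omega_1\dotsb\omega_n$ drawn from $\pp$, define
\[
h=\lim_n\tfrac1nH(w),\qquad h_*=\lim_n\tfrac1nH([v_w]),\qquad L=-\sum_a\pi(a)\log|\det v_a|,\qquad\chi=L-h .
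\]
The limits exist by subadditivity. We have $h_*\leq h$, with equality if distinct words of the same length give distinct M\"obius maps. Let $\sigma_1\geq\sigma_2$ be the singular values of $v_w$. Since $\sigma_1^2$ is comparable to $\pi(w)$, we have $\chi=\lim\frac1n\ee_n\log(\sigma_1/\sigma_2)$. Thus $\chi$ is the purification rate.

\begin{theorem}\label{thm:qubit}
Consider a finite, perfect, irreducible and purifying instrument on a qubit. If some $v_a$ is singular, or if the $[v_a]$ preserve a nonempty finite set, then $\nu_\inv$ is purely atomic. Otherwise $\nu_\inv$ is exact dimensional and
\[
\dim\nu_\inv=\min\Big\{D,\ \frac{h_*}{\chi}\Big\},
\]
where $D=1$ if the $[v_a]$ preserve a common circle and $D=2$ if they do not.
\end{theorem}

Given Kraus operators $v_1,\dotsc,v_k$ of a channel, a choice $u\in U(k)$ of probe basis produces the finite instrument $v_i(u)=\sum_ju_{ij}v_j$.

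\begin{corollary}\label{cor:generic}
Consider an irreducible qubit channel whose Kraus operators span a space containing a rank-one matrix of nonzero trace. For Haar-almost every fixed basis $u$, the instrument $(v_i(u))_i$ purifies and $\dim\nu_\inv=\min\{2,h/(L-h)\}$.
\end{corollary}

These two results are proved in Section~\ref{sec:proof qubit}.

\section{On contracting M\"obius systems}\label{sec:mobius}

Let $\dd$ be the open unit disc and $K=\{|z|\leq\theta\}$ with $0<\theta<1$. Let $\cM$ consist of the identity and the M\"obius maps sending $\dd$ into $K$. Write $|g|=|g'(0)|$. Let $g_1,g_2,\dotsc$ be i.i.d.\ with a countably supported law $p$ on $\cM\setminus\{\mathrm{id}\}$. Put
\[
G_n=g_1\dotsb g_n,\qquad X=\lim_nG_n(0),\qquad h_p=\lim_n\tfrac1nH(G_n),\qquad\chi_p=-\lim_n\tfrac1n\ee\log|G_n| .
\]
In this section $\pp$ and $\ee$ refer to these variables and to auxiliary ones.

\begin{proposition}\label{prop:mobius}
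Assume $H(p)<\infty$ and $\ee|g_1|^{-s}<\infty$ for some $s>0$. Assume that $\supp p$ preserves no nonempty finite subset of the sphere, and that the law $\nu$ of $X$ is exact dimensional, of dimension $\alpha$. Then $\alpha=\min\{D,h_p/\chi_p\}$, where $D=1$ if $\supp p$ preserves a circle and $D=2$ otherwise.
\end{proposition}

The results cited in the introduction do not cover this statement, so we prove it in full. We show that a loss of entropy produces many independent small perturbations of $X$, whose sum is nearly Gaussian. That scheme comes from Breuillard--Varj\'u \cite{BV} and Kittle--Kogler \cite{KK1}. The use of disjoint bands of arbitrarily large depth follows \cite{OAI}. There, entropy at unknown depths is detected through a sumset bound, which relies on the affine structure. We use transversality coming from random multipliers instead.

\subsection{Preliminaries}

Constants $c,C>0$ depend only on $p$ and $K$ and may change from line to line. The symbol $\asymp$ means equality up to such constants. Each $g\in\cM$ has the form $g(0)+g'(0)z/(1-\beta z)$ with $|\beta|\leq1$. Together with the Schwarz--Pick lemma, this gives, for $z,\tilde z\in K$,
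\begin{equation}\label{eq:distortion}
|g(z)-g(\tilde z)|\asymp|g|\,|z-\tilde z|,\qquad|g\tilde g|\asymp|g|\,|\tilde g|,\qquad|G_n|\leq C2^{-cn}.
\end{equation}
Hence $\ee|G_n|^{-s}\leq C^n$, and $\frac1n\log|G_n|\to-\chi_p<0$ almost surely and in $L^1$.

Write $\|\tilde g-g\|=\sup_K|\tilde g-g|$ and $V(g)=(g(0),g(\theta),g(-\theta))\in\rr^6$. We have $\tilde g-g=q/((1-\beta z)(1-\tilde\beta z))$ for a polynomial $q$ of degree at most $2$. Therefore
\begin{equation}\label{eq:quadratic}
\|\tilde g-g\|\asymp\|q\|\asymp|V(\tilde g)-V(g)|,\qquad\sup_K|\tilde g'-g'|\leq C\|\tilde g-g\| .
\end{equation}
Let $H_k$ denote entropy with respect to dyadic cubes of side $2^{-k}$, so that $H_k(X)/k\to\alpha$.

A \emph{gauge} is a function $\gamma(z)=2^{-\sigma}|1-\beta z|^{-2}$ on $K$ with $\sigma\in\rr$ and $|\beta|\leq1$. Gauges are the moduli of derivatives of M\"obius maps without a pole in $\dd$. So $\gamma*g=(\gamma\circ g)|g'|$ is a gauge for $g\in\cM$. To \emph{run $\gamma$ to level $l$} is to take a fresh copy of $(g_i)$ and return $A=G_t$, where $t\geq0$ is the first time with $(\gamma*G_t)(0)\leq2^{-l}$. If $\gamma(0)>2^{-l}$, then for $y\geq0$,
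\begin{equation}\label{eq:overshoot}
\pp\big((\gamma*A)(0)<2^{-l-y}\big)\leq C2^{-sy}.
\end{equation}
Indeed, by \eqref{eq:distortion}, $(\gamma*G_t)(0)$ lies in $(2^{i-l},2^{i+1-l}]$ for at most $C$ times $t$. A jump from there to below $2^{-l-y}$ requires $|g_{t+1}|\leq C2^{-i-y}$. Now sum over $i\geq0$.

A random $G\in\cM$ is \emph{neutral} if $G(X')\sim\nu$ for an independent $X'\sim\nu$. A product $G_t$ at a finite stopping time is neutral. So is any product whose factors are each neutral conditionally on everything drawn before them.

\begin{lemma}\label{lem:geometry}
The support of $\nu$ is infinite. If $D=1$, it lies in a circle. If $D=2$, some product of elements of $\supp p$ has a non-real multiplier at its attracting fixed point.
\end{lemma}

\begin{proof}
Each $g\in\supp p$ maps $\supp\nu$ into itself, which gives the first claim. An invariant circle contains the attracting fixed point of every product, which gives the second.

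Suppose all multipliers are real. Fix $f\in\supp p$ and change coordinates so that $f(z)=\lambda z$ with $0<|\lambda|<1$. Lift products to matrices of determinant one. Their squared traces are real. For a product $g$,
\[
\tr(f^kg)^2=g_{11}^2\lambda^k+2g_{11}g_{22}+g_{22}^2\lambda^{-k}
\]
is real for all $k\geq1$, so $g_{22}^2$ is real. Also $g_{22}\neq0$, since the repelling point of $f$ lies outside $\dd$. Apply this to $gf^k\tilde g$ for all $k$. It shows that $g_{21}\tilde g_{12}g_{22}\tilde g_{22}$ is real, hence so is $(g_{21}/g_{22})\,\tilde g(0)$. Some $g$ has $g_{21}\neq0$, as there is no common fixed point. So all the points $\tilde g(0)$ lie on one line, and $\supp\nu$ lies in a circle. That circle is invariant because $\supp\nu$ is infinite.
\end{proof}

\begin{lemma}[Transversality]\label{lem:transversal}
There are $\kappa>0$ and an integer $C_*$ such that, for all large $m$, all $Q\neq\tilde Q$ in $\cM$ and all $z,\tilde z\in K$,
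\[
\pp\big(|\tilde QG_m(\tilde z)-QG_m(z)|\leq2^{-C_*m}\|\tilde Q-Q\|\big)\leq2^{-\kappa m}.
\]
\end{lemma}

\begin{proof}
Lift the maps to $\mathrm{SL}_2(\cc)$, where $\|g\|^2\asymp|g|^{-1}$. Let $\mathsf S$ be the symmetric square representation. The walk $\mathsf S(G_m)$ is proximal and strongly irreducible, with an exponential moment. For such walks, \cite[Lemma~14.11]{BQ} states that $|f(\mathsf S(G_m)y)|\geq2^{-m}\|\mathsf S(G_m)y\|$ outside an event of probability $2^{-cm}$, uniformly over unit covectors $f$ and unit vectors $y$, for large $m$. Also $|G_m|\geq2^{-Cm}$ outside an event of probability $2^{-m}$. Hence
\begin{equation}\label{eq:linear}
\pp\big(|f(\mathsf S(G_m)y)|\leq2^{-Cm}\big)\leq2^{-cm}.
\end{equation}

The same bound holds for $f(\mathsf S(G_m)y)-\zeta$, uniformly in $\zeta\in\cc$. To see it, split $G_m=AB$ into two halves and let $\tilde B$ be an independent copy of $B$. By the Cauchy--Schwarz inequality,
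\[
\pp\big(|f(\mathsf S(G_m)y)-\zeta|\leq\delta\big)^2\leq\pp\big(|f(\mathsf S(A)y')|\leq2\delta\big),\qquad y'=\mathsf S(B)y-\mathsf S(\tilde B)y .
\]
Apply \eqref{eq:linear} to $B$, with a covector vanishing at $\mathsf S(\tilde B)y$. This bounds $\|y'\|$ below by $2^{-Cm}$ outside an exponentially unlikely event. Then apply \eqref{eq:linear} to $A$.

Finally, $\tilde Q(\tilde x)-Q(x)=b(\tilde{\mathbf x},\mathbf x)/((1-\tilde\beta\tilde x)(1-\beta x))$, where $\mathbf x=(x,1)$ and $b$ is a bilinear form. Write $b=b_s+\lambda\det$ with $b_s$ symmetric. By \eqref{eq:quadratic}, $\|b_s\|\asymp\|\tilde Q-Q\|$. Since $G_m$ preserves $\det$,
\[
|\tilde QG_m(\tilde z)-QG_m(z)|\asymp|G_m|\,\big|b_s(G_m\tilde{\mathbf z},G_m\mathbf z)+\lambda\det(\tilde{\mathbf z},\mathbf z)\big| .
\]
The first term inside the modulus is a matrix coefficient of $\mathsf S(G_m)$ and the second is constant. The lemma follows.
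\end{proof}

\subsection{Switches}

\begin{definition}
A $c_0$-switch of scale $r$ and margin $S>1$ is a pair $(G,\tilde G)$ of neutral random maps such that
\[
\|\tilde G-G\|\leq r\ \text{a.s.},\qquad\pp(\|\tilde G-G\|\geq c_0r)\geq c_0,\qquad\pp(|G|\geq Sr)\geq1-1/S .
\]
\end{definition}

Note that $r\leq1/S$, since $|G|\leq1$.

\begin{lemma}\label{lem:coupling}
For each $c_1>0$ there are $c_0,\ell_0>0$ with the following property. Suppose $G$ is neutral and $H_{k+\ell}(V(G))-H_k(V(G))\geq c_1\ell$, with $k\geq0$ and $\ell\geq\ell_0$. Then $G$ has a coupling with a copy $\tilde G$ that satisfies the first two conditions of a $c_0$-switch, with $r\leq C2^{-k}$.
\end{lemma}

\begin{proof}
Translate the dyadic grids by an independent uniform vector of $[0,1)^6$. This changes each $H_j$ by $O(1)$. So for some $j\in[k,k+\ell)$, the mean entropy of the cube of level $j+1$, given the cube of level $j$, is at least $c_1/2$. Draw $G$ and $\tilde G$ independently given the grid and the cube of level $j$. There are $64$ subcubes. By Fano's inequality, the two points fall in different subcubes with a probability bounded below in terms of $c_1$. The probability that $V(G)$ is within $\eta2^{-j}$ of the boundary of its subcube is $O(\eta)$. Take $\eta$ small and use \eqref{eq:quadratic}.
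\end{proof}

\begin{lemma}\label{lem:switches}
We have $\alpha\leq h_p/\chi_p$. If the inequality is strict, then for some $c_0>0$ there are $c_0$-switches of arbitrarily large margin.
\end{lemma}

\begin{proof}
\emph{Step 1: hidden entropy.} A random vector $Y\in\mathbb Z^6$ has entropy at most $7\ee\log(1+|Y|)+C$. The coordinates of $V(G_n)$ are within $C|G_n|$ of $X$. Hence
\[
|H_k(V(G_n))-H_k(X)|\leq7\ee\log(1+2^k|G_n|)+C .
\]
Taking $k=\lfloor\chi_pn\rfloor$ gives $\alpha\chi_p\leq h_p$.

Suppose now that $h_p-\alpha\chi_p=40\epsilon>0$, and put $k_0=\lfloor(\chi_p+\epsilon)n\rfloor$. Since $\alpha\leq2$, the same estimate gives $H(G_n)-H_{k_0}(V(G_n))\geq30\epsilon n$ for large $n$. We use the parameters
\[
N=2^{C_0n},\qquad m=C_1n,\qquad\Lambda=C_2n .
\]
Here $C_0=\lceil H(p)\rceil+1$, the integer $C_1$ is large in terms of $C_0$, and $C_2$ is a multiple of $8$ that is large in terms of both. In particular $N^2\leq2^{\Lambda/4}$ and $\Lambda>k_0$. For each large $n$ we construct a switch. Its constant $c_0$ will not depend on $n$, and its margin will tend to infinity.

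If $H_{2\Lambda}(V(G_n))-H_{k_0}(V(G_n))\geq10\epsilon n$, apply Lemma~\ref{lem:coupling} to $G_n$. The margin is large because $|G_n|\geq2^{\epsilon n/2-k_0}$ with probability tending to one. We may therefore assume
\begin{equation}\label{eq:hidden}
H(G_n)-H_{2\Lambda}(V(G_n))\geq20\epsilon n .
\end{equation}

\emph{Step 2: clusters.} Let $F$ be the set of products of $n$-tuples of probability at least $1/N$. Then $|F|\leq N$ and $\pp(G_n\notin F)\to0$. By uniform integrability,
\[
\pp(G_n\notin F)\,H(G_n\mid G_n\notin F)\leq\sum_{i\leq n}\ee[-\log p(g_i);\,G_n\notin F]=o(n).
\]
For $t\geq1$, define a partition $\cC_t$ of the values of $G_n$. Values outside $F$ are singletons. Inside $F$, take the classes of the equivalence relation generated by $\|\tilde g-g\|\leq2^{-t\Lambda}$. These partitions are nested and end in singletons. Classes have diameter at most $N2^{-t\Lambda}$, and distinct classes in $F$ are more than $2^{-t\Lambda}$ apart.

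Two elements of $F$ in the same cube of level $2\Lambda$ belong to the same class of $\cC_1$. So \eqref{eq:hidden} gives $H(G_n\mid\cC_1)\geq10\epsilon n$. Let $t_1>\dotsb>t_J$ be the integers $t$ with $\cC_{t+1}\neq\cC_t$. We have no bound on $t_1$, but $1\leq J\leq N$. Put $R=(t_1+1)\Lambda$ and $l_j=R-t_j\Lambda$.

\emph{Step 3: a neutral product.} Let $Y_1,\dotsc,Y_J$ be independent copies of $G_n$. Let $\hat Y_j$ be a fixed representative of the class $\cC_{t_j}(Y_j)$. Let $\tilde Y_j$ be a copy of $Y_j$, conditionally independent given that class. Let $P_1,\dotsc,P_J$ be independent copies of $G_m$.

To \emph{round} a gauge is to move $(\sigma,\beta)$ to a nearest point of a fixed $1/N$-net. This multiplies the gauge by $2^{O(1/N)}$ on $K$. Start from $\gamma_0=1$. At stage $j$, obtain $A_j$ by running $\gamma_{j-1}$ to level $l_j$, and let $\gamma_j$ be the rounding of $\gamma_{j-1}*(A_j\hat Y_jP_j)$. Set
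\[
G=A_1Y_1P_1\dotsb A_JY_JP_J,\qquad Q_j=A_1Y_1P_1\dotsb A_j .
\]
Define $\tilde G,\tilde Q_j$ and $\hat G,\hat Q_j$ by replacing each $Y_i$ by $\tilde Y_i$ and by $\hat Y_i$ respectively. The map $G$ is neutral. Let $\cA$ be generated by all the $A_j,\hat Y_j,P_j$. Given $\cA$, the sequences $(Y_j)$ and $(\tilde Y_j)$ are independent with the same law.

There are at most $N$ roundings, so $|\hat Q_j|\asymp(\gamma_{j-1}*A_j)(0)\leq2^{-l_j}$. Replace the $Y_j$ by the $\hat Y_j$ one at a time, from left to right. Each replacement costs at most $C2^{-l_j}N2^{-t_j\Lambda}$, whence
\begin{equation}\label{eq:diameter}
\|G-\hat G\|,\ \|Q_j-\hat Q_j\|\leq CN^22^{-R}.
\end{equation}

Let $\cE$ be the event that, for all $j$,
\[
|Y_j|\geq2^{-\Lambda/8},\qquad|P_j|\geq2^{-\Lambda/8},\qquad(\gamma_{j-1}*A_j)(0)\geq2^{-l_j-\Lambda/8}.
\]
If these bounds hold at stage $j$, then $|\hat Y_j|\geq|Y_j|/2$ by \eqref{eq:quadratic}. Hence $\gamma_j(0)\geq c2^{-l_j-3\Lambda/8}>2^{-l_{j+1}}$, and \eqref{eq:overshoot} applies at the next stage. Therefore $\pp(\cE^c)\leq NC^m2^{-s\Lambda/8}\leq2^{-n}$, by the choice of $C_2$. Since $l_j\leq R-\Lambda$, \eqref{eq:quadratic} and \eqref{eq:diameter} give, on $\cE$,
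\begin{equation}\label{eq:sizes}
|Q_j|\geq c2^{-l_j-\Lambda/8},\qquad|G|\geq c2^{-R+5\Lambda/8}.
\end{equation}

\emph{Step 4: collisions are rare.} Put $Z_j=\cC_{t_j+1}(Y_j)$ and $\tilde Z_j=\cC_{t_j+1}(\tilde Y_j)$. Suppose $\cE$ holds and $Z_j\neq\tilde Z_j$. Then \eqref{eq:sizes} gives
\[
\|Q_j\tilde Y_j-Q_jY_j\|\geq c2^{-R-9\Lambda/8}\geq2\cdot2^{-R-2\Lambda}.
\]
Composition on the right does not increase distances. By the triangle inequality, for $i=j$ or $i=j-1$,
\begin{equation}\label{eq:apart}
\|\tilde Q_i\tilde Y_i-Q_iY_i\|\geq2^{-R-2\Lambda}.
\end{equation}

Fix $i$ and condition on all the independent inputs except $P_i$. We have $G(0)=Q_iY_iP_i(z)$ and $\tilde G(0)=\tilde Q_i\tilde Y_iP_i(\tilde z)$, where $z,\tilde z\in K$ come from the later stages. These two points depend on $P_i$ only through the rounded gauge $\gamma_i$. When $|P_i|\geq2^{-\Lambda/8}$, that gauge takes at most $CN^3\Lambda$ values. Apply Lemma~\ref{lem:transversal} to each value and sum over $i$. With $k_1=R+2\Lambda+C_*m+1$, we obtain
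\begin{equation}\label{eq:collision}
\pp\big(\cE,\ Z\neq\tilde Z,\ |G(0)-\tilde G(0)|\leq2^{1-k_1}\big)\leq CN^4\Lambda2^{-\kappa m}\leq2^{-n},
\end{equation}
by the choice of $C_1$.

\emph{Step 5: the entropy appears at a known scale.} Let $I_j(g)$ be minus the logarithm of the conditional probability of $\cC_{t_j+1}(g)$ given $\cC_{t_j}(g)$. Put $I=\sum_jI_j(Y_j)$, so that $\pp(\tilde Z=Z\mid\cA,Y)=2^{-I}$. The sum $\sum_jI_j(g)$ telescopes to the information of $g$ within $\cC_1(g)$, a set of at most $N$ points. Hence
\[
10\epsilon n\leq\ee I\leq C_0n,\qquad\operatorname{Var}I\leq\sum_j\ee I_j(G_n)^2\leq\ee\Big(\sum_jI_j(G_n)\Big)^2\leq Cn^2 .
\]
By the Paley--Zygmund inequality, $\pp(I\geq5\epsilon n)\geq c$.

Consider the $\cA$-conditional mass of the square of level $k_1$ containing $G(0)$. By \eqref{eq:collision} and Markov's inequality, it is at most $2^{-I}+2^{-n/2}$ outside an event of probability $o(1)$. Therefore $H_{k_1}(V(G)\mid\cA)\geq cn$. With $k=R-\Lambda/2$, \eqref{eq:diameter} gives $H_k(V(G)\mid\cA)\leq6$. Conditioning decreases conditional entropy, so
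\[
H_{k_1}(V(G))-H_k(V(G))\geq cn-6,\qquad k_1-k\asymp n .
\]
Lemma~\ref{lem:coupling} now provides the coupling. The margin tends to infinity because $|G|\geq c2^{\Lambda/8-k}$ on $\cE$.
\end{proof}

\begin{lemma}\label{lem:gauss}
If for some $c_0>0$ there are $c_0$-switches of arbitrarily large margin, then $\alpha\geq D$.
\end{lemma}

\begin{proof}
\emph{Step 1: construction.} Fix distinct points $x_1,x_2,x_3\in\supp\nu$. Choose products $f_1,f_2,f_3$ of elements of $\supp p$ with $f_i(K)\subset B(x_i,\eta)$. If $D=2$, let $f$ be a product with a non-real multiplier $\lambda$, and put $f_4=f^e$ and $f_5=f^{e+1}$. If $D=1$, put $f_4=f_5=\mathrm{id}$. The constants $e$ and then $\eta$ are chosen in Step~2. Let $U$ be a product of an independent, bounded, random number of the $g_i$, which equals each of $f_1,\dotsc,f_5$ with positive probability. It is neutral.

Fix $\delta>0$ and a large integer $J$. Take independent switches $(Y_j,\tilde Y_j)$ of scales $r_j$ and margins $S_j$, for $1\leq j\leq J$. Take independent copies $U_j,W_j$ of $U$, and let $r<r_1$. We build the product
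\[
A_1U_1Y_1W_1\dotsb A_JU_JY_JW_J .
\]
Here $A_j$ is obtained by running the gauge $|F_j'|$ to level $\log(r_j/r)$, where $F_j$ is the product of the earlier stages. Call stage $j$ \emph{late} if $|F_j|\leq r/r_j$.

If stage $j$ is not late and $S_j$ is large, then \eqref{eq:overshoot} gives $|F_{j+1}|\geq c(\delta,J)S_jr$ with conditional probability at least $1-\delta/J$. Choose the switches in the order $J,J-1,\dotsc,1$, each with a margin that is large in terms of $\delta$, $J$ and the preceding choices. Then the probability that some stage is late is at most $\delta$, for every $r<r_1$. We can also make $J\sum_jr_j$ as small as we wish.

Let $\xi_1,\dotsc,\xi_J$ be independent fair bits. Replace $Y_j$ by $\tilde Y_j$ whenever $\xi_j=1$, leaving all other factors unchanged. Apply the resulting product to an independent $X'\sim\nu$, and call the result $X^\xi$. By neutrality, $X^\xi\sim\nu$.

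Put $P_j=F_jA_jU_j$ and $\psi_j=P_j\tilde Y_j-P_jY_j$. Always $|P_j|\leq Cr/r_j$. By \eqref{eq:quadratic}, both $\psi_j$ and $\psi_j'$ are bounded by $Cr$ on $K$. Let $z_j\in W_j(K)$ be the point to which $Y_j$ is applied in $X^0$, and put $a_j=\psi_j(z_j)$. Later replacements move this point by at most $C\sum_ir_i$. Making the replacements from right to left gives
\begin{equation}\label{eq:sum}
\Big|X^\xi-X^0-\sum_j\xi_ja_j\Big|\leq CJr\sum_ir_i\leq r,\qquad|a_j|\leq Cr .
\end{equation}

\emph{Step 2: the increments do not degenerate.} If $D=1$, put $\phi(a)=|a|$. If $D=2$, put $\phi(a)=|\operatorname{Re}(\bar\zeta a)|$ for a given unit complex number $\zeta$. We claim that there is $c_1>0$, independent of $\zeta$, $J$, $\delta$ and $r$, with the following property. Conditionally on the earlier stages, if stage $j$ is not late, then
\begin{equation}\label{eq:success}
\inf_{z\in W_j(K)}\phi(\psi_j(z))\geq c_1r
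\end{equation}
with probability at least $c_1$.

Put $Q=F_jA_j$. With probability at least $c_0/2$, we have $|Q|\asymp r/r_j$ and $\|\tilde Y_j-Y_j\|\geq c_0r_j$. By \eqref{eq:quadratic}, $|\tilde Y_j(x_i)-Y_j(x_i)|\geq cr_j$ for some $i$. Moreover,
\[
\psi_j(x_i)=(QU_j)'(Y_j(x_i))\,\big(\tilde Y_j(x_i)-Y_j(x_i)\big)\,(1+O(r_j)).
\]
If $D=2$, then $(Qf^{e+1})'/(Qf^e)'\to\lambda$ as $e\to\infty$, uniformly on $K$ and in $Q\in\cM$. Since $\lambda$ is not real, we can fix $e$ so that one of the choices $U_j=f_4$, $U_j=f_5$ gives $\phi(\psi_j(x_i))\geq cr$. If $D=1$, this bound is immediate for $U_j=\mathrm{id}$. For $\eta$ small, the choice $W_j=f_i$ then gives \eqref{eq:success}. Both choices occur with a fixed positive probability, which proves the claim.

The event \eqref{eq:success} is determined by the first $j$ stages, and it implies $\phi(a_j)\geq c_1r$. Compare with a binomial variable, and let $\zeta$ range over a fixed fine net if $D=2$. For $J$ large, with probability at least $1-2\delta$, the real $2\times2$ matrix $\sum_ja_ja_j^{\mathsf T}$ has $D$ eigenvalues at least $cJr^2$.

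\emph{Step 3: smoothing.} Take $r=2^{-k}/\sqrt J$ with $k$ large. Let $\mathcal G$ be generated by everything except $\xi$. Given $\mathcal G$, the terms $2^k\xi_ja_j$ are independent and bounded by $C/\sqrt J$. Their sum has bounded variance, so $H_k(X^\xi\mid\mathcal G)\leq C$ by \eqref{eq:sum}. On the event of Step~2, its covariance has $D$ eigenvalues at least $c$.

Fix $m\in\nn$. By Lindeberg's theorem and compactness of the possible covariances, for $J$ large enough in terms of $m$, every square of level $k+m$ has conditional mass at most $C2^{-Dm}$ on that event. The constant does not depend on $m$. Thus, for all large $k$,
\[
H_{k+m}(X)-H_k(X)\geq H_{k+m}(X^\xi\mid\mathcal G)-H_k(X^\xi\mid\mathcal G)\geq(1-2\delta)Dm-C .
\]
Summing over multiples $k$ of $m$ gives $\alpha\geq(1-2\delta)D-C/m$. Let $m\to\infty$ and $\delta\to0$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:mobius}]
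Lemmas~\ref{lem:geometry} and~\ref{lem:switches} give $\alpha\leq\min\{D,h_p/\chi_p\}$. If $\alpha<h_p/\chi_p$, Lemmas~\ref{lem:switches} and~\ref{lem:gauss} give $\alpha\geq D$.
\end{proof}

\section{Proof of the main results}\label{sec:proofs}

\subsection{Regeneration: Proof of Theorem~\ref{thm:regen}}\label{sec:proof regen}

We repeatedly subtract a fixed measure from the conditional law of the future. Subtracting a common density is a classical coupling device -- see for example \cite{You99}. Here we apply it to functions of the limiting effect of the record, the martingale limit used in \cite{BFPP}.

Define the operator-valued measure $M$ on $\Omega^\nn$ by $\tr(\rho M(A))=\pp_\rho(A)$. Since $\rho_*>0$, we have $M(d\omega)=Z(\omega)\pp(d\omega)$, where $Z\geq0$ is bounded and $\tr(\rho_*Z)=1$. Its conditional expectation given the first outcomes $w$ is $e_w=T_w^*\one/\pi(w)$. Splitting a record as $w\omega$,
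\begin{equation}\label{eq:split}
M(dw\,d\omega)=T_w^*M(d\omega)\,\mu^{\otimes n}(dw).
\end{equation}
Put $\ell_w(Y)=\tr(y_wY)$ and
\[
R_wY=T_w^*Y/\pi(w)-\ell_w(Y)e_w .
\]
Call a subspace $W\subset\cH$ \emph{admissible} if it contains all the $M(A)$, is invariant under almost every $T_a^*$, and satisfies
\[
\varepsilon_n:=\ee_nr_w\to0,\qquad r_w:=\|R_w|_W\| .
\]

The span of the $M(A)$ is always admissible. Its invariance follows from \eqref{eq:split}. If $A_n$ is the event that the record after time $n$ lies in $A$, then
\[
R_wM(A)=\ee[(Z-e_w)1_{A_n}\mid w].
\]
The mean norm of this expression tends to zero by martingale convergence. If the instrument is stable, then $\cH$ is admissible too, because $\ee_n\|R_w^*\rho\|=\ee_\rho\|\rho_n-y_{\omega_1\dotsb\omega_n}\|$.

Fix an admissible $W$ and the compact set $\cS=\{Y\in W:Y\geq0,\ \tr(\rho_*Y)=1\}$. For a function $f\geq0$ on $\cS$, let $[f]$ be its H\"older seminorm of exponent $1/2$. Define
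\[
\mathsf Q_f=f(Z)\,\pp,\qquad m(f)=\ee f(Z),\qquad f_w(Y)=\ell_w(Y)f(T_w^*\cdot Y),
\]
where $T_w^*\cdot Y$ is the multiple of $T_w^*Y$ lying in $\cS$. We set $f_w(Y)=0$ if $\ell_w(Y)=0$. By \eqref{eq:split}, $\pp(dw\,d\omega)=\ell_w(Z(\omega))\pp(dw)\pp(d\omega)$ and $Z(w\omega)=T_w^*\cdot Z(\omega)$ almost surely. Writing $w\mathsf Q$ for the image of $\mathsf Q$ under $\omega\mapsto w\omega$, we get, for every $n$,
\begin{equation}\label{eq:condition}
\mathsf Q_f=\ee_n\,w\mathsf Q_{f_w},\qquad m(f)=\ee_n\,m(f_w).
\end{equation}

\begin{lemma}\label{lem:decomposition}
There is $\delta>0$ with the following property. Let $\varphi\geq0$ be Lipschitz on $\cS$, with $m(\varphi)=1$ and with support of diameter at most $\delta$. Then for each $f\geq0$ with $[f]<\infty$ there is a measure $p_f$ on nonempty words such that
\[
\mathsf Q_f=\int w\mathsf Q_\varphi\,p_f(dw),\qquad p_f(|w|>n)\leq C2^{-cn}\big(m(f)+[f]\big).
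\]
The constants do not depend on $f$. If the instrument is finite, $p_f(w)>0$ implies $f_w>0$ on $\supp\varphi$.
\end{lemma}

\begin{proof}
\emph{Step 1: $f_w$ is almost linear.} We claim that $\Delta_w=f_w-f(e_w)\ell_w$ satisfies
\begin{equation}\label{eq:almost linear}
\|\Delta_w\|_\infty+[\Delta_w]\leq C[f]\,r_w^{1/2}.
\end{equation}
Take $Y,Y'\in\cS$ with $\ell=\ell_w(Y)\geq\ell'=\ell_w(Y')$ and $\ell>0$. Since $T_w^*\cdot Y=e_w+R_wY/\ell$,
\[
|f(T_w^*\cdot Y)-f(e_w)|\leq C[f](r_w/\ell)^{1/2}.
\]
This gives the uniform bound. Next,
\[
\Delta_w(Y)-\Delta_w(Y')=(\ell-\ell')\big(f(T_w^*\cdot Y)-f(e_w)\big)+\ell'\big(f(T_w^*\cdot Y)-f(T_w^*\cdot Y')\big).
\]
For the first term, use $\ell-\ell'\leq C(\ell\|Y-Y'\|)^{1/2}$. The second term is absent if $\ell'=0$. Otherwise use $\|T_w^*\cdot Y-T_w^*\cdot Y'\|\leq Cr_w\|Y-Y'\|/(\ell\ell')$. Both terms are at most $C[f](r_w\|Y-Y'\|)^{1/2}$, which proves the claim.

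Fix $N$, and put $\epsilon=\sup_{n\geq N}\varepsilon_n^{1/2}$. Since $m(\ell_w)=1$, \eqref{eq:condition} and \eqref{eq:almost linear} give, for $n\geq N$,
\begin{equation}\label{eq:DF}
|\ee_nf(e_w)-m(f)|\leq C\epsilon[f],\qquad\ee_n[f_w]\leq Cm(f)+C\epsilon[f].
\end{equation}

\emph{Step 2: a lower bound.} The operator $\cL f=\ee_1f_w$ is positive and satisfies $\cL^nf=\ee_nf_w$. It maps $\tr(\sigma\,\cdot)$ to $\tr(\Phi^*(\sigma)\,\cdot)$. In particular it fixes the constant function $1=\tr(\rho_*\,\cdot)$, so it contracts the uniform norm. By \eqref{eq:almost linear}, $\cL^Nf$ is within $C\epsilon[f]$ of $\tr(\sigma\,\cdot)$, where $\sigma=\ee_Nf(e_w)y_w\geq0$.

Irreducibility and compactness give $\frac1d\sum_{j<d}\Phi^{*j}\sigma\geq c_0\tr(\sigma)\rho_*$, with $0<c_0\leq1$ independent of $\sigma$. Let $\bar\ee=\frac1d\sum_{j<d}\ee_{N+j}$. Then
\begin{equation}\label{eq:lower}
\bar\ee f_w\geq c_0m(f)-C\epsilon[f]\quad\text{on }\cS .
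\end{equation}

\emph{Step 3: one subtraction.} Put
\[
a_w=\frac{\min_{\supp\varphi}f_w}{\max\varphi},\qquad\check f_w=f_w-a_w\varphi\geq0 .
\]
For $Y_0\in\supp\varphi$ we have $a_w\max\varphi\geq f_w(Y_0)-\delta^{1/2}[f_w]$. The constants so far do not depend on $\varphi$ or $N$. Choose $\delta$ with $C\delta^{1/2}\leq c_0/2$, where $C$ is the constant in \eqref{eq:DF}. Also $a_w\leq m(f_w)$, so $[\check f_w]\leq[f_w]+m(f_w)[\varphi]$. By \eqref{eq:DF} and \eqref{eq:lower}, there are $c_1\in(0,1)$ and $C_1$, depending on $\varphi$ but not on $N$, such that
\[
\bar\ee\,m(\check f_w)\leq(1-c_1)m(f)+C_1\epsilon[f],\qquad\bar\ee\,[\check f_w]\leq C_1m(f)+C_1\epsilon[f].
\]
Let $\mathsf N(f)=m(f)+c_1[f]/(2C_1)$. For $N$ large enough,
\begin{equation}\label{eq:round}
\mathsf Q_f=\bar\ee\,a_w\,w\mathsf Q_\varphi+\bar\ee\,w\mathsf Q_{\check f_w},\qquad\bar\ee\,\mathsf N(\check f_w)\leq(1-c_1/2)\,\mathsf N(f).
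\end{equation}

\emph{Step 4: iteration.} Apply \eqref{eq:round} to each remainder $\check f_w$, and repeat. After $k$ rounds the remainders have total mass at most $(1-c_1/2)^k\mathsf N(f)$, and the words used have length at most $k(N+d)$. Summing the subtracted terms gives $p_f$ and its tail bound. A remainder attached to a concatenated word $w$ is bounded by a multiple of $f_w$. This gives the last assertion.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:regen}]
Let $\varphi$ be a normalized small bump around a point of the support of the law of $Z$. Then $p=p_\varphi$ is a probability measure. Iterating $\mathsf Q_\varphi=\int w\mathsf Q_\varphi\,p(dw)$ shows that $\mathsf Q_\varphi$ is the law of $B_1B_2\dotsb$. Finally, $\pp_\rho=\mathsf Q_f$ for $f=\tr(\rho\,\cdot)$, and $m(f)+[f]$ is bounded uniformly in $\rho$. Take $p_\rho=p_f$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:hmm}]
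Consider the Markov chain on pairs $(w,j)$ with $p(w)>0$ and $0\leq j<|w|$. It reads the current block letter by letter, then draws a new block. It is irreducible with exponential return times, and its stationary law is $p(w)/\tau$, where $\tau=\ee|B_1|$. Its stationary output is the Ces\`aro limit of the shifts of $\pp_\rho$, which is $\pp$.

If the instrument is primitive, Step~2 shows that $\cL^n\varphi\to1$ uniformly. Step~3 then gives $\ee_na_w>0$ for $f=\varphi$ and all large $n$. For $N$ large, both lengths $N$ and $N+1$ therefore occur as blocks, and the chain is aperiodic. An irreducible aperiodic chain with exponential return times is a finitary factor of an i.i.d.\ process \cite{AS}.
\end{proof}

\subsection{Invariant measure: Proof of Theorem~\ref{thm:exact}}\label{sec:proof exact}

Let $r$ be the smallest rank of a nonzero $T_w$. A word of rank $r$ occurs in the stationary record with positive probability. So it is a factor of a concatenation $b$ of some number $k$ of blocks. Every concatenation of blocks has $\pi>0$, hence $T_b$ has rank $r$. Let $E$ be its range.

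Group the blocks into consecutive $k$-tuples, and cut only after each occurrence of the tuple forming $b$. The resulting words are again i.i.d.\ with exponential tails, and we take them as the new blocks. They all end with $b$. For two new blocks $B,\tilde B$, the maps $T_B$ and $T_{\tilde B}T_B$ are nonzero with range in $E$. By minimality of $r$, both ranges equal $E$. So $T_{\tilde B}$ is invertible on $E$.

Now take any such $p$, and represent the two-sided record by the stationary chain of Corollary~\ref{cor:hmm}. The past reads $\dotsb B_2B_1u$. Here $u$ is the part already read of the current block, and the $B_i$ are i.i.d.\ and independent of $u$. The word $u$ is empty with positive probability. So almost sure properties of the stationary past hold for $w_n=B_n\dotsb B_1$, and $\xi=\lim y_{w_n}\in E$ exists. As $u$ is a prefix of a block, $T_u$ is injective on $E$. Hence $y_\infty=T_u\cdot\xi$, which is \eqref{eq:mixture}.

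Put $g_i=T_{B_i}|_E$ and $G_n=g_1\dotsb g_n$. We have $\|g_i\|\leq C$. Under (a), $|\det g_i|\geq2^{-C|B_i|}$. The same bound holds under (b) by Liouville's inequality. Indeed, $\det g_i=\tr\wedge^rT_{B_i}$ is a nonzero value of an integer polynomial in the entries of the $T_a$, with degree and logarithmic height $O(|B_i|)$. Thus $\log\|g_i^{-1}\|$ is integrable.

If $r=1$, then $\xi$ is constant and $\nu_\inv$ is atomic. Assume $r\geq2$. The sequence $s_n=\sum_{|w|=n}\|{\wedge^2}T_w\|^{1/2}$ is submultiplicative. With $W=\cH$ we have $\|{\wedge^2}T_w\|\leq C\pi(w)^2r_w$, so $s_n\leq C\varepsilon_n^{1/2}\to0$. Hence $s_n$ decays exponentially. By Markov's inequality and the Borel--Cantelli lemma, almost surely for large $n$,
\[
\|{\wedge^2}G_n\|\leq\|{\wedge^2}T_{w_n}\|\leq2^{-cn}\pi(w_n)^2 .
\]
Since $T_{w_n}=G_{n-1}T_{B_n}$ and $T_{w_n}|_E=G_n$, we also have $c\|G_n\|\leq\pi(w_n)\leq C\|G_{n-1}\|$. So the top Lyapunov exponent is simple. Moreover, $G_{n-1}$ maps the bounded vector $T_{B_n}\rho_*$ to $\pi(w_n)y_{w_n}$, whose norm is at least $2^{-o(n)}\|G_{n-1}\|$. Therefore $y_{w_n}$ approaches the leading singular direction in the image of $G_{n-1}$. Its limit $\xi$ spans the top Oseledets space.

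Ledrappier and Lessa \cite[Theorem~2.2]{LL} proved that, for a countably supported law on $\mathrm{SL}_m(\rr)$ with finite first moment, the law of the top Oseledets space is exact dimensional. Apply this to $(g_i\oplus g_i)/|\det g_i|^{1/r}$. The map $\ell\mapsto\ell\oplus\ell$ embeds lines smoothly into planes, so $\nu_p$ is exact dimensional.

Each term of \eqref{eq:mixture} is a bi-Lipschitz image of $\nu_p$ and is absolutely continuous with respect to $\nu_\inv$. By the Besicovitch differentiation theorem, the local dimension of $\nu_\inv$ equals $\dim\nu_p$ almost everywhere for each term. The theorem follows.\qed

\subsection{Qubits: Proof of Theorem~\ref{thm:qubit}}\label{sec:proof qubit}

By Corollary~\ref{cor:hmm}, $\pp$ is ergodic. If $v_a$ is singular, the letter $a$ occurs in the past almost surely. So $\nu_\inv$ is carried by the countable orbit of the range of $v_a$. A finite invariant set carries an invariant measure, which is $\nu_\inv$ by uniqueness. We now exclude these two cases.

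\emph{Step 1: the blocks contract a disc.} Take $W=\cH$. Since $\ee_n(\det e_w)^{1/2}=(\sum_a|\det v_a|)^n\to0$, the effect $Z$ has rank one almost surely. Let $\Pi_0$ be the projector corresponding to a point of the support of its law. For $\delta'$ small, Lemma~\ref{lem:decomposition} applies to a multiple $\varphi$ of
\[
Y\mapsto\big(\tr(\Pi_0Y)-(1-\delta')\tr Y\big)_+ .
\]
The rays on which $\varphi>0$ form an open spherical cap $O$, and $\supp\varphi$ is the convex hull of the points of $\cS$ representing $\overline O$. Hence $\varphi_w>0$ on $\supp\varphi$ if and only if $[v_w^*]\overline O\subset O$.

Let $\dd$ be the complement of the closed cap antipodal to $\overline O$, and choose a coordinate in which it is the unit disc. The antipodal map conjugates $[v^*]$ to $[v]^{-1}$. The condition therefore reads
\begin{equation}\label{eq:good}
[v_w]\,\overline\dd\subset\dd .
\end{equation}
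By Lemma~\ref{lem:decomposition}, every block satisfies \eqref{eq:good}.

\emph{Step 2: the blocks generate the whole group.} Any nonempty word $w$ satisfying \eqref{eq:good} can be made a block. Indeed, use \eqref{eq:condition} with $f=\varphi$ and $n=|w|$. Subtract a small positive multiple of $\varphi$ from $\varphi_w$, and apply Lemma~\ref{lem:decomposition} to all the remaining functions. This gives another block law, which charges $w$ and only charges words satisfying \eqref{eq:good}. By averaging block laws, we can include any finite set of such words.

Fix a block $b$. The map $[v_b]$ has an attracting point $x_+\in\dd$ and a repelling point $x_-\notin\overline\dd$. If $[v_w]x_+\neq x_-$, then $b^kwb^k$ satisfies \eqref{eq:good} for large $k$. The forward orbit of $x_+$ is infinite. So for each letter $a$ there is a word $w$ with $[v_w]x_+\neq x_-$ and $[v_av_w]x_+\neq x_-$. Include $b$ and the corresponding words $b^kwb^k$ and $b^kwab^k$ among the blocks. The blocks then generate the same group of M\"obius maps as the letters.

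Finally, cut only after occurrences of the block $b$. The new blocks include $b$ and $\tilde bb$ for every other old block $\tilde b$, so the group is unchanged. They all map $\dd$ into a disc $K\subset\dd$ containing $[v_b]\overline\dd$.

\emph{Step 3: entropy and exponent.} Put $g_i=[v_{B_i}]$ and $\tau=\ee|B_1|$. For $g=[v]\in\cM$ we have $|g|\asymp\sigma_2(v)/\sigma_1(v)$. So $|g_i|^{-1}\leq C^{|B_i|}$, which gives the moment condition of Proposition~\ref{prop:mobius}. A random word of mean length $\ell$ has entropy at most $(\ell+1)\log(|\Omega|+1)$, so the entropy is finite. Both $G_n(0)$ and $y_{B_n\dotsb B_1}$ approach the leading singular direction in the image of $G_n$. Hence $X=\xi$. By Theorem~\ref{thm:exact}, its law is exact dimensional with the same dimension as $\nu_\inv$.

Kingman's theorem for the stationary record and the law of large numbers give $\chi_p=\tau\chi$. To compare entropies, write the stationary past as $\dotsb B_2B_1u$, and let $w$ consist of its last $\lfloor n\tau\rfloor$ letters. Then
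\[
[v_w]=[v_u]\,G_n\,[v_{u'}]^{\pm1},
\]
where $u$ and $u'$ have mean length $o(n)$. So $|H([v_w])-H(G_n)|=o(n)$, and $h_p=\tau h_*$. Proposition~\ref{prop:mobius} gives the formula.\qed

\begin{proof}[Proof of Corollary~\ref{cor:generic}]
Let $\mathcal V$ be the span of the Kraus operators. In a suitable basis it contains $e=\operatorname{diag}(1,0)$. A space of singular $2\times2$ matrices has a common kernel or a common range. So irreducibility provides an invertible $b\in\mathcal V$ with $b_{21}\neq0$.

For small $t>0$ and $1\leq j\leq k$, the matrices $e+jtb$ are invertible. In the coordinate $z$ of the vector $(1,z)$, they act on the disc $|z|\leq(k+1)t|b_{21}|$ by $z\mapsto jtb_{21}+O(t^2)$. The images are disjoint and lie in that disc. So distinct words of the same length in these matrices are not proportional. They are the $v_j(u)$ for some $u\in M_k(\cc)$, and a nonzero polynomial on $M_k(\cc)$ is nonzero almost everywhere on $U(k)$. For almost every $u\in U(k)$, the $v_j(u)$ are therefore invertible and $h_*=h$.

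The rational function $(\tr v)^2/\det v$ is not constant on $\mathcal V$, since it is unbounded near $e$. Each row of $u$ is uniformly distributed, so this function is non-real at every $v_j(u)$, for almost every $u$. Such a matrix is not a multiple of a unitary and preserves no circle. Its finite invariant sets consist of fixed points, and irreducibility excludes a common fixed point. Theorem~\ref{thm:qubit} applies with $D=2$.
\end{proof}

\section{An example}\label{sec:xpl}

We consider the tetrahedral measurement of Blanchard, Jadczyk and Olkiewicz \cite{BJO}. Let $n_1,\dotsc,n_4$ be unit vectors with algebraic coordinates forming a regular tetrahedron, and let $\vec\sigma$ be the Pauli matrices. For $0<t<1$, put
\[
v_a=\frac{\one+t\,n_a\cdot\vec\sigma}{2\sqrt{1+t^2}},\qquad\kappa=\frac{2t}{1+t^2}.
\]
Then $v_a^*v_a=(\one+\kappa\,n_a\cdot\vec\sigma)/4$, so $\kappa$ is the strength of the measurement. Here $L=2-\frac12\log(1-\kappa^2)$.

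\begin{proposition}
For every $t$, $\dim\nu_\inv=\min\{2,h_*/\chi\}$. If $\kappa>\sqrt3/2$, then $\dim\nu_\inv<2$, so $\nu_\inv$ is singular. If $\kappa\leq3/4$ is transcendental, then $\dim\nu_\inv=2$.
\end{proposition}

\begin{proof}
The map $[v_a]$ is hyperbolic with fixed points $\pm n_a$. There is no common fixed point, and these eight points do not lie on a circle. So Theorem~\ref{thm:qubit} applies with $D=2$. If $\kappa>\sqrt3/2$, then $L>3$. As $h_*\leq h\leq2$, we get $h_*/(L-h)<2$.

For $t$ near $1$, the map $[v_a]$ sends small caps around all the $n_b$ into the cap around $n_a$. Thus distinct words of the same length give distinct maps. Each such statement is the nonvanishing of a polynomial in $t$ with algebraic coefficients. It therefore holds for all transcendental $t$, and then $h_*=h$.

In any state, the squares of the four outcome probabilities sum to at most $(1+\kappa^2/3)/4$. Hence $h\geq2-\log(1+\kappa^2/3)$. The condition $h\geq2(L-h)$ follows from $4(1-\kappa^2)\geq(1+\kappa^2/3)^3$, which holds for $\kappa\leq3/4$.
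\end{proof}

A fixed measurement with four outcomes can thus produce an invariant measure of full dimension, with no randomization of the probe.

\end{document}
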